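\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}

\newcommand{\sphere}{\mathbb{S}}
\newcommand{\K}{\operatorname{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\Cts}{Cts}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\fib}{fib}
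\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\colim}{colim}

\title{Chromatic overlaps and a periodic generating hypothesis for finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq5$. We prove that a map of finite $p$-local spectra which is $\K(m)$-locally essential for one $m$ is nonzero on $\K(n)$-local homotopy groups, with coefficients in a generalized Moore spectrum, for every sufficiently large $n$.
\end{abstract}
\maketitle

\section{Introduction}

Freyd's generating hypothesis \cite{Freyd} predicts that a map of finite spectra which is zero on homotopy groups is null. Devinatz and Hopkins proposed to study it one chromatic height at a time. Devinatz carried this out at height one and odd primes: if $f\colon X\to\sphere$ is zero on homotopy groups, then $L_1f$ is null \cite{Dev90}; see also \cite{Dev98}.

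Several later results are negative. Barthel showed that homotopy groups are not faithful on compact $\K(n)$-local spectra \cite{Barthel}. Ma and Xu disproved the algebraic analogues for $BP_*BP$-comodules \cite{MX}, and Ma, Shi, Xu, and Zhang disproved the equivariant analogue for every nontrivial finite group \cite{MSXZ}.

The $\K(n)$-local sphere, however, also remembers the lower heights through the overlaps $L_{\K(h)}L_{\K(n)}\sphere$. For $h=n-1$, Huang \cite{Huang} identified the overlap with a Tate construction, and Barthel--Mann--Ray--Schlank--Senger--Weinstein--Zhou \cite{BMRSSWZ} related it to the Fargues--Fontaine curve. For $p>n+1$, a filtration of $L_{n-1}L_{\K(n)}\sphere$ is constructed in \cite{OpenAI}. One may therefore hope that a map which escapes the homotopy groups at its own height is caught at a larger one. We prove that this always happens, provided we use homotopy groups with Moore coefficients.

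A \emph{Moore family} is a set $\M$ of nonzero finite $p$-local spectra which contains $\sphere$ and has the following property: each $M\in\M$, of type $j$, has a $v_j$-self map $v$ such that $M/v^i\in\M$ for infinitely many $i$. Here $v=p$ if $j=0$. The periodicity theorem \cite{HS} supplies such families, consisting of spectra $\sphere/(p^{i_0},\ldots,v_{j-1}^{i_{j-1}})$. We fix one, arbitrarily and independently of the map to be detected.

\begin{maintheorem}[Theorem \ref{main}]
Let $p\geq5$, and let $f\colon X\to Y$ be a map of finite $p$-local spectra such that $L_{\K(m)}f\neq0$ for some $m\geq1$. For every sufficiently large $n$, there is an $M\in\M$ of type $n$ for which
\[
f_*\colon\pi_*L_{\K(n)}(X\otimes M)\longrightarrow\pi_*L_{\K(n)}(Y\otimes M)
\]
is nonzero.
\end{maintheorem}

The hypothesis on $f$ is clearly necessary. Thus a map of finite spectra vanishes on all these periodic homotopy groups if and only if all its $\K(n)$-localizations are null. There is no restriction on the target or on the Adams--Novikov filtration of $f$. We do not prove Freyd's conjecture itself: the detecting classes have Moore coefficients, and we do not lift them to the unlocalized category.

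The assumption $p\geq5$ enters only through the following result.

\begin{maintheorem}[Theorem \ref{nil}]
Let $p\geq5$. After $p$-completion, every finite spectrum is a retract of a shift of $\Sigma^\infty_+W$ for a compact nilmanifold $W$.
\end{maintheorem}

This shows that $f$ is detected by the cohomotopy of a compact $p$-adic Lie group, and it remains to find that cohomotopy inside a localized sphere. The height $h$ stratum of Lubin--Tate space carries an \'etale $\GL_{n-h}(\Z_p)$-torsor. Following the method that \cite{BMRSSWZ} use in coheight one, we show that its total space, modulo the Morava stabilizer group, is highly connected when $h$ is large. We use this twice. The first application replaces the Lie group by $\GL_r(\F_p)$, by means of transchromatic character theory, and the second removes the group altogether. As in \cite{Huang}, Mathew's descendability theorem lets us pass lower-height localizations through Morava descent.

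\section*{Notation and Conventions}
\begin{itemize}
\item $\sphere$ is the $p$-local sphere, $k=\overline{\F}_p$, and $\bK=\mathbb{C}_p^\flat$. We write $\LC$ and $\Cts$ for locally constant and continuous functions. For $\Gamma$ profinite, $\sphere^{B\Gamma}=\Tot\LC(\Gamma^\bullet,\sphere)$. For a space $W$, $\sphere^W$ is the dual of $\Sigma^\infty_+W$.
\item $\HH_n$ is the Honda formal group of height $n$ over $k$. Its endomorphism algebra is $D_n$, and $G_n=\OO_{D_n}^\times$. Its Lubin--Tate theory is $E_n$, with $\pi_0E_n=W(k)[[u_1,\ldots,u_{n-1}]]$. Put $I_h=(p,u_1,\ldots,u_{h-1})$.
\item For a perfect ring $P$ with a formal group of exact height $h$, $E(P)$ is its Lubin--Tate theory. By \cite[Theorem 5.0.2]{Lurie}, $\mathbb{E}_\infty$-maps from $E(P)$ to a complex periodic $\K(h)$-local ring $R$ are the same as maps $P\to\pi_0R/I_h$ together with an isomorphism of formal groups.
\item Put $C_n^\bullet=E(\LC(G_n^\bullet,k))$ and $\sphere_n=\Tot C_n^\bullet=L_{\K(n)}\sphere W(k)$. The $\Tot$ tower is pro-constant, by base change from \cite[Proposition 10.10]{Mathew}. Hence exact functors preserve this totalization. If $Z$ is finite of type $n$, a basis of $k$ over $\F_p$ exhibits $Z\otimes\sphere_n$ as a sum of copies of $L_nZ=L_{\K(n)}Z$.
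\item For $Z$ finite, a class in $\pi_*(Z\otimes\Tot U^\bullet)$ has \emph{filtration at most $s$} if it is nonzero in $\pi_*(Z\otimes\Tot_sU^\bullet)$. Classes in $\pi_*L_nZ$ are measured in $C_n^\bullet$.
\item If $M$ has type $h$ and $v_h$-self map $v$, and $R$ is $L_n$-local, then $M\otimes L_{\K(h)}R\simeq v^{-1}(M\otimes R)$ \cite[Section 6]{HSt}.
\end{itemize}

\section{Finite spectra as retracts of nilmanifolds}

In this section $p\geq5$ and all spectra are $p$-completed. The construction imitates a monotone Boolean circuit. An \emph{$r$-cube} is a functor from $\{0<1\}^r$ to spectra. A $1$-cube $A=(\partial\colon A_0\to A_1)$ determines a local system $\Phi A$ on $B\Z$, with fiber $A_0\oplus A_1$ and monodromy $1+\partial$. Applying $\Phi$ in every variable turns an $r$-cube into a local system on $B\Z^r$.

Call an $r$-cube $A$ \emph{accessible} if $\Phi A$ is a retract of a shift of the fiberwise unreduced suspension spectrum of $B\pi\to B\Z^r$, where $\pi\to\Z^r$ is a surjection from a finitely generated torsion-free nilpotent group. We can \emph{contract} two variables of a cube using the pairing
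\[
\langle A,B\rangle=\cofib\big(A_0\otimes B_0\xrightarrow{(\partial\otimes1,\,-1\otimes\partial)}(A_1\otimes B_0)\oplus(A_0\otimes B_1)\big).
\]

\begin{lemma}\label{contract}
Accessible cubes are closed under shifts, external products $\boxtimes$, and contractions.
\end{lemma}

\begin{proof}
For external products, take products of groups. For a contraction, restrict to the antidiagonal circle in the two variables, and then take the colimit over that circle. These operations replace $\pi$ by a subgroup and compose its map to the base with a projection, so they preserve our class of local systems. On $\Phi A\boxtimes\Phi B$, with monodromies $t$ and $t'$, they give
\[
\cofib(t\otimes t'^{-1}-1)\simeq\cofib(t\otimes1-1\otimes t')=\cofib(\partial\otimes1-1\otimes\partial).
\]
The last map raises $i+j$ by one on $\bigoplus A_i\otimes B_j$, so its cofiber has $\langle A,B\rangle$ as a summand. This is a retraction of colimit-preserving functors, and it therefore applies to any cube, in the presence of other variables.
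\end{proof}

\begin{lemma}\label{small}
Let $r\leq3$. Suppose $A$ is the completion of an $r$-cube of finite spectra whose vertices add up to a wedge of at most four $0$-spheres. Then $A$ is accessible.
\end{lemma}

\begin{proof}
Let $\Lambda$ be $\pi_0$ of the fiber of $\Phi A$ before completion. It is a lattice of rank $\rho\leq4$ with a unipotent action of $\Z^r$. Take $\pi=\Lambda\rtimes\Z^r$. The group $\mu_{p-1}\subset\Z_p^\times$ acts on the completed fiber $B\Lambda^\wedge_p$, commutes with $\Z^r$, and has weight $j$ on $H_j$. Since $p\geq5$, the weight one summand has homology only in degree one. It is thus a local system of wedges of circles with homology $\Lambda\otimes\Z_p$, as is $\Sigma\Phi A$. The fiber of $B\GL_\rho(\sphere^\wedge_p)\to B\GL_\rho(\Z_p)$ is $(2p-3)$-connected. Hence the two local systems on $B\Z^r$ are equivalent.
\end{proof}

\begin{theorem}\label{nil}
Every finite spectrum is, after $p$-completion, a retract of a shift of $\Sigma^\infty_+B\pi$ for a finitely generated torsion-free nilpotent group $\pi$.
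\end{theorem}

\begin{proof}
Put $P_1=(0\to\sphere)$, $P_0=(\sphere=\sphere)$, and $J=(\sphere\to0)$. There is a triangle
\[
P_1\xrightarrow{\alpha}P_0\xrightarrow{\beta}J\xrightarrow{\gamma}\Sigma P_1,
\]
and $\langle A,P_1\rangle=A_0$, $\langle A,P_0\rangle=A_1$, $\langle A,J\rangle=\cofib(\partial)$. For a monotone Boolean function $\phi$, let $[\phi]$ be the cube which is constantly $\sphere$ where $\phi=1$, and zero elsewhere. Contraction with $[x\vee y]=\fib(\beta\boxtimes\beta)$ is the identity functor.

The autoequivalence $\tau(A)=(A_1\to\cofib\partial)$ takes $\alpha,\beta,\gamma$ to $\beta,\gamma,\Sigma\alpha$, up to units. It is therefore given by contraction with $\fib(\beta\boxtimes\gamma)$. The vertices of this cube add up to three $0$-spheres. By Lemmas \ref{contract} and \ref{small}, applying $\tau$ in any variable preserves accessibility.

The cube $\fib(\alpha\boxtimes\beta\boxtimes\gamma)$ is an extension of $P_1\boxtimes P_0\boxtimes J$ by $P_0\boxtimes J\boxtimes P_1$. It has four $0$-spheres, so it is accessible. Applying powers of $\tau$, we see that
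\[
[x\vee y\vee z]=\fib(\beta\boxtimes\beta\boxtimes\beta)\quad\text{and}\quad[x\vee(y\wedge z)]=\fib(\gamma\boxtimes\alpha\boxtimes\alpha)
\]
are accessible. Contracting $A(x)$ with these in the variable $x$ gives $A(y\vee z)$ and $A(y\wedge z)$. Contracting $A(y,z)$ with the second one in $y$ and $z$ gives $A(x,x)$. Starting from $P_1=[x]$, these substitutions produce $[\phi]$ for every nonconstant monotone $\phi$.

Let $T$ be a nonempty proper subcomplex of the simplex on $\{1,\ldots,r\}$. Let $\phi(x)=1$ if $\{i:x_i=0\}$ is empty or a face of $T$. The colimit of $[\phi]$ over the cube with its last vertex removed is $\Sigma^\infty_+T$. The total cofiber of $[\phi]$ is thus $\Sigma\Sigma^\infty T$. It is the contraction of $[\phi]$ with $J^{\boxtimes r}$, so it is an accessible $0$-cube. Every finite spectrum is a shift of some $\Sigma^\infty T$.
\end{proof}

\section{The height $h$ stratum of Lubin--Tate space}

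Fix $h,c\geq1$ and $n=h+c$. Let $\G$ be the universal deformation of $\HH_n$, regarded as a $p$-divisible group, and put $A_0=\pi_0E_n/I_h$. For $j\geq1$, the ring of Drinfeld bases $x_{1,j},\ldots,x_{n,j}$ of $\G[p^j]$ is finite over $\pi_0E_n$ and regular with these parameters \cite[Section 4]{Drinfeld}. Setting the last $h$ of them to zero gives
\[
A_j=k[[x_{1,j},\ldots,x_{c,j}]].
\]
The maps $A_0\to A_1\to\cdots$ are finite flat. The ring $A_j[u_h^{-1}]$ classifies $c$-tuples in $\G[p^j]$ which map to a basis of the \'etale quotient \cite[Lemma II.2.1]{HT}. Put $A_\infty=\colim A_j$. Write $\mathfrak m_j$ for the maximal ideal of $A_j$, and $\widehat A_\infty$ for the $\mathfrak m_0$-adic completion. Each $(x_{i,j})_j$ defines an $\widehat A_\infty$-point of the universal cover $\lim_p\G$. By rigidity, this cover is $\widetilde\HH_n=\operatorname{Spf}k[[X^{1/p^\infty}]]$; see \cite{SW}.

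\begin{lemma}\label{perfect}
The ring $A_\infty$ is perfect, and $\operatorname{Spf}\widehat A_\infty\to\widetilde\HH_n^{\,c}$ is an isomorphism. The locus $u_h\neq0$ corresponds to the $\Q_p$-linearly independent tuples.
\end{lemma}

\begin{proof}
Over $A_1$, let $\G'$ be the quotient of $\G$ by the subgroup of order $p^c$ generated by the $x_{i,1}$. Multiplication by $p$ induces an isogeny $\G'\to\G$ of degree $p^h$. Its kernel is generically connected, so it is the kernel of the $h$th power of Frobenius. Thus $\G$ is a Frobenius twist over $A_1$, and $A_0\subset A_1^p$. Since $[p](x)\in A_0[[x^p]]$, it follows that $A_j\subset A_{j+1}^p$.

Put $q=p^n$. We have $x_{i,1}\equiv x_{i,j}^{q^{j-1}}$ modulo $\mathfrak m_1\mathfrak m_j$, so the elements $x_{i,j}^{q^{j-1}}$ generate $\mathfrak m_1A_j$. The map in the statement sends $X_i^{1/q^j}$ to $x_{i,j}$ modulo $\mathfrak m_0$. Taking $j=2$ and raising to the $q$th power shows that the images of the $X_i^{1/q}$ generate $\mathfrak m_1\widehat A_\infty$. We also obtain
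\[
k[X_1^{1/p^\infty},\ldots,X_c^{1/p^\infty}]/(X_1^{1/q},\ldots,X_c^{1/q})\cong A_\infty/\mathfrak m_1.
\]
On both sides, the associated graded ring is polynomial on $c$ generators over this quotient. So the map of completions is an isomorphism.

At a geometric point, the $(x_{i,j})_j$ generate the Tate module of the \'etale part of $\G$. This module has rank $c$ exactly when $u_h\neq0$.
\end{proof}

In particular, $\Spec A_\infty[u_h^{-1}]$ is the $\GL_c(\Z_p)$-torsor of bases of the \'etale Tate module over the perfection of $A_0[u_h^{-1}]$.

We now work with v-sheaves over $\Spd\bK$, whose characteristic $p$ structure sheaf is denoted $\OO$. For bundles $\OO(\lambda)$ on the Fargues--Fontaine curve we refer to \cite[Chapter II]{FS}. Let $\Omega_c$ classify extensions of $\OO(1/h)$ by the trivial bundle of rank $c$ whose $c$ extension classes are $\Q_p$-independent at every geometric point. The middle term of an extension has degree one and nonnegative slopes. So this condition says that it is $\OO(1/n)$ at every geometric point.

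Let $F=\Q_{p^h}$. For $S$ affinoid perfectoid over $\bK$, write $\A^1_S$ for the diamond of the affine line over the untilt of $S$ over $\mathbb{C}_p$. The sheaf of extensions of $\OO(1/h)$ by the trivial line bundle is $\A^1_S/\underline F$. This follows from the sequence $0\to\OO(-1)\to\OO(0)\to i_*\mathbb{C}_p\to0$ on the curve for $F$.

\begin{lemma}\label{poincare}
There is a constant $0<\kappa<1$, independent of $S$, with the following property. Restriction from a closed disc of radius $r$ in $\A^1_S$ to the concentric disc of radius $\kappa r$ kills $H^{>0}(-,\OO)$ and takes $H^0(-,\OO)$ into $\OO(S)$. In particular $R\Gamma(\A^1_S,\OO)=\OO(S)$.
\end{lemma}

\begin{proof}
Let $\epsilon=(1,\zeta_p,\zeta_{p^2},\ldots)$ and $\delta=|\epsilon-1|$. Adjoining all $p$-power roots of $z$ to the annulus $\delta\leq|z|\leq\delta^{-1}$ gives an affinoid perfectoid $\Z_p$-cover. The cohomology of the annulus is therefore computed by the operator $T^a\mapsto(\epsilon^a-1)T^a$ on convergent series $\sum_{a\in\Z[1/p]}b_aT^a$ with $b_a\in\OO(S)$. For $a\neq0$,
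\[
|\epsilon^a-1|=\delta^{p^{v_p(a)}}\geq\delta^{|a|_\infty}.
\]
So the operator is injective on series without constant term, and each such series is in its image after restriction to $|z|=1$. The remaining part of $H^1$ consists of multiples of the class of the cover $z^{1/p}$, which splits on $|z-1|\leq|p|^3$. The annulus lies in $|z-1|\leq\delta^{-1}$, so we can take $\kappa=|p|^3\delta$.
\end{proof}

For $c=1$, the next lemma is a weak form of a computation in \cite{BMRSSWZ}, which also starts from the presentation $\A^1/\underline F$.

\begin{lemma}\label{connected}
For $\omega\colon\Omega_c\to\Spd\bK$, the cone of $\OO\to R\omega_*\OO$ lies in cohomological degrees at least $h$.
\end{lemma}

\begin{proof}
This property of a map is v-local on the base and stable under composition. So it suffices to prove it for $\Omega_j\to\Omega_{j-1}$, over an affinoid perfectoid $S$ on which the first $j-1$ classes lift to sections $z_i$ of $\A^1_S$. The fiber is then
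\[
(\A^1_S\setminus V)/\underline F,\qquad V=F\oplus\Q_pz_1\oplus\cdots\oplus\Q_pz_{j-1}.
\]
The group $F$ is the union of the lattices $p^{-a}\OO_F$, and restriction between successive lattices is zero on mod $p$ cohomology in positive degrees. Hence $R\Gamma(\A^1_S/\underline F,\OO)=\OO(S)$. It remains to show that cohomology with supports in $V$ vanishes in degrees at most $h$.

Limits preserve this bound, so we may replace $F$ by a lattice $U=p^{-a}\OO_F$. Put $\Lambda=U\oplus\bigoplus\Z_pz_i$. By quasicompactness, the absolute values of the elements of $\Lambda\setminus p\Lambda$ are bounded above and away from zero on $S$. The cosets of $\Lambda$ in $V$ thus form a locally finite family of disjoint $U$-stable closed sets, and it suffices to treat supports in $\Lambda$. This cohomology is the limit of those with supports in the closed tubes
\[
T_l=\{z:|z-\lambda|<|p|^l\text{ for some }\lambda\in\Lambda\}.
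\]
Write $\mathcal H^q(T)$ for the v-sheaf on $S$ associated with $S'\mapsto H^q_T(\A^1_{S'},\OO)$. Lemma \ref{poincare} gives $\mathcal H^0(T_l)=0$. By the Leray spectral sequence, it is enough to show that $\{H^i([S/\underline U],\mathcal H^q(T_l))\}_l$ is pro-zero for $i<h$ and each $q$.

Fix $l$ and $q$, and put $D=\{|z|<|p|^l\}$ and $\mathcal N=\mathcal H^q(D)$. We claim that all sufficiently small translations act trivially on $\mathcal N$. A small closed disc $\mathbb B$ around zero acts on the pair $(\A^1_S,D)$. Pull a class back to $\A^1_S\times\mathbb B$ along the action and along the projection. The difference is a degree $q$ class on $\A^1_S$, supported in $D$, with coefficients in the reduced cohomology complex of $\mathbb B$. Shrinking $\mathbb B$ by $\kappa$ is zero on the cohomology sheaves of this complex. Shrinking it $q+1$ times therefore kills the difference, which proves the claim.

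Choose $b$ such that $p^b\Lambda$ preserves $D$ and acts trivially on $\mathcal N$. For $l'$ large, $T_{l'}$ is a disjoint union, indexed by $\Lambda/p^{b+1}\Lambda$, of translates of a subset of $D$. So the transition map factors as
\[
\mathcal H^q(T_{l'})\to\Ind_{p^{b+1}\Lambda}^{\Lambda}\mathcal N\to\Ind_{p^{b}\Lambda}^{\Lambda}\mathcal N\to\mathcal H^q(T_l).
\]
On $U$-cohomology, the middle map is a sum of corestrictions from $p^{b+1}U$ to $p^bU$ with trivial coefficients. The mod $p$ homology sheaves of $\underline{\Z}_p^h$ are the constant sheaves $\bigwedge^i\F_p^h$, so these corestrictions can be computed for $p\Z^h\subset\Z^h$. There corestriction is multiplication by $p^{h-i}$ in degree $i$, and it vanishes for $i<h$.
\end{proof}

Let $\U$ be the locus $u_h\neq0$ in the perfectoid open polydisc $\Spd\widehat A_\infty\times_k\Spd\bK$. Let $\widetilde\U\to\U$ be the $G_h$-torsor of isomorphisms between $\HH_h$ and the connected part of $\G$. The following is the two-tower isomorphism of \cite{BMRSSWZ}; we give a proof of the form we need.

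\begin{lemma}\label{towers}
There is a $G_h\times\GL_c(\Z_p)$-equivariant isomorphism $[\widetilde\U/G_n]\cong\Omega_c$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the v-sheaf of exact sequences
\[
0\to\OO(0)^c\to\OO(1/n)\to\OO(1/h)\to0.
\]
It is a $D_n^\times$-torsor over $\Omega_c$. Sections of $\OO(1/n)$ are the points of $\widetilde\HH_n$ \cite[Proposition II.2.5]{FS}. By Lemma \ref{perfect}, the first arrow therefore defines a map $\mathcal Z\to\U$, which is a pseudo-torsor under $D_h^\times$.

We construct an equivariant map $\widetilde\U\to\mathcal Z$ over $\U$. Given an $(R,R^+)$-point of $\widetilde\U$, let $\mathbb D$ be the covariant Dieudonn\'e module of $\G_{R^+}$, normalized so that $\Q_p/\Z_p$ has the unit module. The deformation datum identifies its vector bundle with $\OO(1/n)$, and the level structure gives a map $W(R^+)^c\to\mathbb D$. Over $W(R)$ this map is split injective, and its cokernel is identified with the Dieudonn\'e module of $\HH_h$. The integral Robba ring $\mathcal R^{\rm int}\subset W(R)$ has $p$ in its Jacobson radical and has quotient $R$ modulo $p$. So the map is already split injective over $\mathcal R^{\rm int}$, and $p\varphi^h$ makes its cokernel an \'etale $\varphi^h$-module. Base change of these modules from $\mathcal R^{\rm int}$ to $W(R)$ is fully faithful \cite[Theorem 8.5.3]{KL}. Hence the identification of the cokernel descends to $\mathcal R^{\rm int}$, and passing to vector bundles gives a point of $\mathcal Z$.

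It follows that $\mathcal Z=\widetilde\U\times^{G_h}D_h^\times$. On the other hand, the determinant of an exact sequence lies in $\Q_p^\times$ once we identify both determinant bundles with $\OO(1)$. Uniformizers of $D_n$ and $D_h$ change its valuation by $\pm1$. Thus $\mathcal Z/G_n=\Omega_c\times\Z$, and $\widetilde\U/G_n$ is an open and closed fundamental domain for the translation action of $D_h^\times/G_h=\Z$. Since $\Omega_c$ is connected by Lemma \ref{connected}, this domain is a single copy of $\Omega_c$.
\end{proof}

\section{Cohomotopy of $p$-adic groups in the chromatic overlap}

We keep $n=h+c$. For a closed subgroup $\Gamma\subset\GL_c(\Z_p)$, define
\[
\B_\Gamma^\bullet=E\Big(\OO\big(\underline{G_h\times G_n\times\Gamma}^{\,\bullet}\times\widetilde\U\big)\Big),\qquad\B_\Gamma=\Tot\B^\bullet_\Gamma.
\]
The formal group is the connected part of $\G$, or equivalently $\HH_h$ with its $G_h$-action. There is an evident ring map $\sphere^{B\Gamma}\to\B_\Gamma$. Put $H_j=(\Z/p^j)^c$, and let $\Gamma_j$ be the image of $\Gamma$ in $\GL(H_j)$.

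\begin{lemma}\label{theta}
For each $j$, the level structure induces a map of cosimplicial $\mathbb{E}_\infty$-rings
\[
(C_n^\bullet)^{B(H_j\rtimes\Gamma_j)}\longrightarrow\B^\bullet_\Gamma.
\]
In particular, there is a map $C_n^\bullet\to\B_\Gamma^\bullet$.
\end{lemma}

\begin{proof}
The ring $E_n^0BH_j$ is finite free over $\pi_0E_n$ and represents $\G[p^j]^c$. So $L_{\K(h)}(C_n^q)^{BH_j}$ has a factor $\mathcal E_j^q$ with
\[
\pi_0\mathcal E_j^q/I_h=\Cts(G_n^q,A_j)[u_h^{-1}].
\]
This factor is even periodic, and $I_h$ is regular on it. The colimit $P^q$ of these quotients is perfect by Lemma \ref{perfect}. The universal property of Lubin--Tate theory then gives
\[
L_{\K(h)}\colim_j\operatorname{Map}(\Gamma_j^r,\mathcal E_j^q)\simeq E(\LC(\Gamma^r,P^q)),
\]
naturally in $q$ and $r$. The cosimplicial ring in $r$ is augmented by $((C_n^q)^{BH_j})^{h\Gamma_j}$. Take the diagonal, and map to functions on $\widetilde\U$.
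\end{proof}

We use the following standard comparison. If a map of cosimplicial spectra is an isomorphism on $E_2^{i,*}$ for $i\leq s$, then it preserves the property of having filtration at most $s$. Indeed, by induction on $r$, it is injective on $E_r^{i,*}$ for $i\leq s$ and surjective for $i\leq s-r+1$.

Let $Z$ be finite of type at least $h$. For a perfect $k$-algebra $P$ with formal group $\HH_h$, we have
\[
\pi_t(Z\otimes E(P))=W(P)\otimes_{W(k)}\pi_t(Z\otimes E_h).
\]
The last module has a finite $G_h$-stable filtration whose quotients are characters $\chi\colon G_h\to k^\times$. Comparisons of $E_2$-terms may thus be checked with coefficients in $\chi$. Also, locally constant and continuous cochains of a compact $p$-adic Lie group with coefficients in $\bK\otimes\chi$ have the same cohomology. This is because $\F_p$ has a resolution by finitely generated free modules over the Iwasawa algebra \cite{Lazard}.

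\begin{lemma}\label{inject}
Let $Z$ be finite of type at least $h$, and let $W$ be a connected finite complex of dimension $d$ with a homomorphism $\pi_1W\to\Gamma$. Suppose $y\in\pi_*(L_hZ\otimes\sphere^{B\Gamma})$ restricts to a class of filtration at most $s$ in $\pi_*L_h(Z\otimes\sphere^W)$. If $s+d<h$, then $y$ is nonzero in $\pi_*(Z\otimes\B_\Gamma)$.
\end{lemma}

\begin{proof}
Let $U^\bullet$ be the diagonal of $E(\LC(G_h^q\times\Gamma^r,\bK))$. Restriction to $W$ factors through $\Tot_d$ in the variable $r$, by cellular approximation. Extension of scalars from $k$ to $\bK$ is split injective. So $y$ is nonzero after applying $\Tot_s$ in $q$ and $\Tot_d$ in $r$. The shuffle triangulation of $\Delta^s\times\Delta^d$ shows that this projection factors through $\Tot_{s+d}U^\bullet$. Thus $y$ has filtration at most $s+d$ in $U^\bullet$.

It remains to show that $Z\otimes U^\bullet\to Z\otimes\B_\Gamma^\bullet$ is an isomorphism on $E_2^{i,*}$ for $i<h$. Fix a pseudo-uniformizer $\varpi\in\bK$. The space $\widetilde\U$ is exhausted by the affinoid perfectoids on which all $|X_i|^j\leq|\varpi|$ and $|u_h|\geq|\varpi|^j$, and the restriction maps have dense image. So $\OO$ has no higher cohomology on its product with a profinite set. By Lemma \ref{towers}, the map with coefficients in $\chi$ is therefore
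\[
H^i(G_h\times\Gamma,\bK\otimes\chi)\longrightarrow H^i([\Omega_c/(G_h\times\Gamma)],\OO\otimes\chi).
\]
This is an isomorphism for $i<h$ by Lemma \ref{connected}.
\end{proof}

\begin{lemma}\label{fixed}
If $h^2$ divides $c$, there is a map of cosimplicial $\mathbb{E}_\infty$-rings $C_n^\bullet\to E(\Cts(G_h^\bullet,\bK))$.
\end{lemma}

\begin{proof}
The space $\mathbb{C}_p/F$ of extension classes is an infinite-dimensional vector space over $D_h$. Choose a free $\OO_{D_h}$-submodule of rank $c/h^2$. A $\Z_p$-basis of it is a $\bK$-point of $\Omega_c$, fixed by the graph of a continuous homomorphism $G_h\to\GL_c(\Z_p)$. Lift the point to $\widetilde\U$. By Lemma \ref{towers}, the lift is fixed by the graph of a continuous homomorphism $G_h\to G_n\times\GL_c(\Z_p)$. Restriction to it gives a map $\B^\bullet_{\GL_c(\Z_p)}\to E(\Cts(G_h^\bullet,\bK))$, which we compose with Lemma \ref{theta}.
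\end{proof}

We next produce cohomotopy classes from torsors. Let $R^\bullet$ be a cosimplicial $\K(h)$-local $\mathbb{E}_\infty$-algebra over $C_n^\bullet$, and let $\overline R{}^q$ be the perfection of $\pi_0R^q/I_h$. Suppose we are given a $\Gamma$-torsor over $\Spec\overline R{}^\bullet$. The ring $\pi_0R^q$ is derived $I_h$-complete, hence henselian along $I_h$. So the torsor lifts uniquely to a faithfully flat ind-\'etale $R^q$-algebra $\widetilde R^q$. Its Amitsur complex $\LC(\Gamma^\bullet,\widetilde R^q)$ totalizes to $R^q$ and receives a map from $\LC(\Gamma^\bullet,\sphere)$. We obtain a \emph{characteristic map}
\[
\sphere^{B\Gamma}\longrightarrow\Tot R^\bullet.
\]
It is natural in $R^\bullet$ and under extension of the structure group. For the tautological torsor over $\B_\Gamma^\bullet$, it is the evident map.

\begin{lemma}\label{factor}
\leavevmode
\begin{enumerate}
\item For every closed $\Gamma\subset\GL_c(\Z_p)$, the composite $\sphere^{B\GL_c(\Z_p)}\to\sphere^{B\Gamma}\to\B_\Gamma$ factors through $L_{\K(h)}\sphere_n$.
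\item Let $\Gamma$ be the full preimage of a subgroup $G\subset\GL(H_j)$. Let $Q$ be a finite group containing $N=H_j\rtimes G$, and suppose that the image of $N_Q(H_j)$ in $\GL(H_j)$ is exactly $G$. Then the evident map factors as
\[
\sphere^{B\Gamma}\to L_{\K(h)}(\sphere_n^{BQ})\xrightarrow{\rm res}L_{\K(h)}(\sphere_n^{BN})\to\B_\Gamma.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $R^\bullet=L_{\K(h)}C_n^\bullet$ with the torsor of bases of the \'etale Tate module. Its pullback to $\B_\Gamma^\bullet$ is induced from the tautological $\Gamma$-torsor.

For (2), take $R^\bullet=L_{\K(h)}((C_n^\bullet)^{BQ})$, which totalizes to $L_{\K(h)}(\sphere_n^{BQ})$. The ring $E_n^0BQ$ is finite over $\pi_0E_n$. By \cite{GS,Stapleton}, its geometric points over a point of height $h$ are, naturally in $Q$, the conjugacy classes of continuous homomorphisms from the dual of the \'etale Tate module to $Q$. Hence the map
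\[
\Spec A_\infty[u_h^{-1}]\times^{\GL_c(\Z_p)}\big(\operatorname{Hom}(\Z_p^c,Q)/Q\big)\longrightarrow\Spec\overline R{}^0
\]
is integral and bijective on geometric points. Both schemes are perfect, so it is an isomorphism. The other cosimplicial degrees follow by flat base change, since $BQ$ is $\K(n)$-locally dualizable.

By hypothesis, the class of $\Z_p^c\to H_j\subset Q$ has stabilizer $\Gamma$. Its orbit therefore determines a factor of $R^\bullet$ carrying a $\Gamma$-torsor. Take the characteristic map of this factor, followed by its inclusion as a summand. The map to $\B_\Gamma^\bullet$ from Lemma \ref{theta} is evaluation at this very homomorphism. So it factors through the chosen factor and pulls the torsor back to the tautological one.
\end{proof}

\section{Proof of the main theorem}

Let $g\colon Z\to Z'$ be a map of finite spectra. We say that $g$ is \emph{detected at height $n$ in filtration at most $s$} if there are $M\in\M$ of type $n$ and $z\in\pi_*L_n(Z\otimes M)$ such that $gz$ has filtration at most $s$. Every nonzero class has finite filtration, by pro-constancy. We omit $s$ when its value does not matter.

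\begin{lemma}\label{reduce}
Let $M\in\M$ have type at most $n$, and let $y\in\pi_*(Z'\otimes M\otimes\sphere_n)$ have filtration at most $s$. There is a map $M\to M'$, with $M'\in\M$ of type $n$, under which $y$ still has filtration at most $s$. If $y$ is in the image of $g$, then $g$ is detected at height $n$ in filtration at most $s$.
\end{lemma}

\begin{proof}
Let $\{M_I\}$ be a cofinal tower of generalized Moore spectra of type $n$ \cite[Section 4]{HSt}. The descent spectral sequence for $Z'\otimes M\otimes M_I$ consists of $W(k)$-modules of finite length from $E_2$ on. Inverse limits of these are exact, so the spectral sequence for $Z'\otimes M$ is their limit on each page. Thus $y$ has filtration at most $s$ after smashing with some $M_I$.

If $M$ has type less than $n$, its self map $v$ is nilpotent on $M\otimes M_I$. Hence the image of $y$ in $\Tot_s$ is not divisible by $v^i$ for large $i$, and it survives in $M/v^i$. Choose $i$ with $M/v^i\in\M$ and repeat. For the last assertion, write a preimage of $y$ as a finite $W(k)$-linear combination of classes from $\pi_*L_n(Z\otimes M')$. One of them has image of filtration at most $s$.
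\end{proof}

\begin{lemma}\label{raise}
If $g$ is detected at height $h$, there is an $s$ such that $g$ is detected at height $h+ah^2$ in filtration at most $s$ for every $a\geq1$.
\end{lemma}

\begin{proof}
Choose $M$ and $z\in\pi_*L_h(Z\otimes M)$ such that $gz$ has filtration at most $s$. After smashing with $M$, the first of the maps
\[
C_h^\bullet\to E(\LC(G_h^\bullet,\bK))\to E(\Cts(G_h^\bullet,\bK))
\]
is split injective, and the second is an isomorphism on $E_2$. So $gz$ has filtration at most $s$ in the last term. The same holds for $v^igz$, since $v$ acts invertibly there.

Put $n=h+ah^2$. For some $i$, the image of $v^iz$ in $v^{-1}(Z\otimes M\otimes\sphere_n)$ lifts to a class $z'\in\pi_*(Z\otimes M\otimes\sphere_n)$. The map of Lemma \ref{fixed} takes $gz'$ to $v^igz$. Therefore $gz'$ has filtration at most $s$, and Lemma \ref{reduce} applies.
\end{proof}

\begin{lemma}\label{group}
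Let $b\geq2$, and let $G\subset\GL_b(\Z/p^j)$ contain the scalars. Let $G$ act diagonally on $H=((\Z/p^j)^b)^b$, and put $N=H\rtimes G$. For every sufficiently large $r$, there is an embedding $N\subset\Sigma_r$ such that the normalizer of $H$ in $\GL_r(\F_p)$ induces exactly $G$ on $H$.
\end{lemma}

\begin{proof}
Give each proper subgroup $J\subset H$ a multiplicity $\mu(J)\geq1$, so that two subgroups have the same multiplicity exactly when they lie in one $G$-orbit. The group $N$ acts faithfully on $\coprod_J(H/J)^{\sqcup\mu(J)}$. Add fixed points to obtain a set of size $r$.

Let $w$ be an automorphism of $H$ induced by the normalizer. It preserves the isomorphism class of the permutation module. The modules $\F_p[H/J]$ are indecomposable and pairwise nonisomorphic, so Krull--Schmidt gives $wJ\in G\cdot J$ for all $J$. Hence $w$ preserves the $b$ coordinate subgroups and their pairwise diagonals. It therefore acts diagonally, by a matrix $w_0$. Finally, let $J$ be generated by the standard basis $(e_1,\ldots,e_b)\in H$. The relation $wJ=gJ$ says that $w_0$ is a scalar multiple of $g$.
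\end{proof}

\begin{theorem}\label{main}
Let $p\geq5$, and let $f\colon X\to Y$ be a map of finite $p$-local spectra such that $L_{\K(m)}f\neq0$ for some $m\geq1$. For every sufficiently large $n$, there is an $M\in\M$ of type $n$ such that $\pi_*L_{\K(n)}(f\otimes M)\neq0$.
\end{theorem}

\begin{proof}
We first detect $f$ with a compact $p$-adic Lie group. The map $f\otimes DX$ takes the coevaluation class to the adjoint of $f$, so it is detected at height $m$ by Lemma \ref{reduce}. By Theorem \ref{nil}, $f\otimes\sphere^W$ is then detected at height $m$ for a nilmanifold $W=B\pi$. By Lemma \ref{raise}, there are $s$ and $h>s+\dim W$, a spectrum $M\in\M$ of type $h$, and a class
\[
z\in\pi_*L_h(X\otimes M\otimes\sphere^W)
\]
such that $fz$ has filtration at most $s$.

The pro-$p$ completion $\widehat\pi$ has the same mod $p$ cohomology as $\pi$, and it embeds as a unipotent subgroup of some $\GL_b(\Z_p)$ with $b\geq2$. Put $c=b^2$. Embed $\Gamma_\infty=\widehat\pi\times\Z_p^\times$ diagonally in $\GL_c(\Z_p)$, with $\Z_p^\times$ acting by scalars. Let $\Gamma(j)$ be the preimage of its reduction modulo $p^j$.

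The elements of order $p$ in $\GL_c(\Z_p)$ form a compact set disjoint from $\Gamma_\infty$. So for large $j$ the group $\Gamma(j)$ has no such element, and it has $p$-cohomological dimension $c^2$ \cite{Lazard,Serre}. This uniform bound lets us pass to the colimit in the Atiyah--Hirzebruch spectral sequences, giving
\[
\colim_j\sphere^{B\Gamma(j)}/p\simeq\sphere^{B\Gamma_\infty}/p.
\]
Restriction from the right side to $\sphere^{B\widehat\pi}/p\simeq\sphere^W/p$ is split surjective. As $M$ is $p$-power torsion, $z$ lifts to a class $\widetilde z\in\pi_*(L_h(X\otimes M)\otimes\sphere^{B\Gamma})$ for some $\Gamma=\Gamma(j)$. By Lemma \ref{inject},
\begin{equation}\label{first}
f\widetilde z\neq0\quad\text{in }\pi_*(Y\otimes M\otimes\B_\Gamma).
\end{equation}

Next we pass to a finite group. Put $n_1=h+c$, and let $G$ be the reduction of $\Gamma$ modulo $p^j$. Choose $N\subset\Sigma_r\subset Q=\GL_r(\F_p)$ as in Lemma \ref{group}, where $r$ is any integer beyond some bound $r_0$. Lemma \ref{factor}(2) carries $\widetilde z$ into $v^{-1}(X\otimes M\otimes\sphere_{n_1}^{BQ})$. Clearing denominators and using \eqref{first}, we obtain
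\[
z_1\in\pi_*(X\otimes M\otimes\sphere_{n_1}^{BQ})
\]
such that $fz_1$ is nonzero on $BN$.

The spectrum $Y\otimes M\otimes\sphere_{n_1}^{BN}$ is the limit, over the skeleta of $BN$ and a Moore tower of type $n_1$, of spectra whose homotopy groups have finite length over $W(k)$. There is no $\lim^1$ term, so $fz_1$ is nonzero on a finite skeleton $BN^{(d)}$. By Lemma \ref{reduce}, this persists along a map $M\to M_1$ with $M_1\in\M$ of type $n_1$. Tate vanishing \cite{HSad} says that the norm
\[
M_1\otimes\sphere_{n_1}\otimes BQ_+\longrightarrow M_1\otimes\sphere_{n_1}^{BQ}
\]
is an equivalence. Hence the image of $z_1$ comes from a finite skeleton $BQ^{(e)}$. Consider the map of finite spectra
\[
\nu\colon\Sigma^\infty_+BQ^{(e)}\xrightarrow{\rm norm}\sphere^{BQ}\xrightarrow{\rm res}\sphere^{BN^{(d)}}.
\]
We have shown that $f\otimes\nu$ is detected at height $n_1$.

Finally we remove the finite group. By Lemma \ref{raise}, there is an $s'$ such that $f\otimes\nu$ is detected in filtration at most $s'$ at every height $h'=n_1+an_1^2$ with $a\geq1$. Take $h'>s'+d$. Applying the norm to a detecting class gives $M'\in\M$ of type $h'$ and
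\[
z_2\in\pi_*(L_{h'}(X\otimes M')\otimes\sphere^{BQ})
\]
such that $fz_2$ has filtration at most $s'$ on $BN^{(d)}$.

Inflate $z_2$ to $\GL_r(\Z_p)$, which contains $N$ as a group of permutation matrices. We now use Section 4 with lower height $h'$, coheight $r$, and $n=h'+r$. By Lemma \ref{inject}, $fz_2$ is nonzero in $\pi_*(Y\otimes M'\otimes\B_N)$. By Lemma \ref{factor}(1), it follows that $f$ is nonzero on
\[
\pi_*(X\otimes M'\otimes L_{\K(h')}\sphere_n)=v^{-1}\pi_*(X\otimes M'\otimes\sphere_n).
\]
So it is nonzero before inverting $v$, and Lemma \ref{reduce} shows that $f$ is detected at height
\[
n=n_1+an_1^2+r.
\]
Here $n_1$ is fixed, $r\geq r_0$ is arbitrary, and $a$ is any integer that is sufficiently large in terms of $r$. Letting $r$ run through $n_1^2$ consecutive values gives every sufficiently large $n$.
\end{proof}

As an example, we obtain a periodic form of the double annihilator property that the generating hypothesis predicts for the stable stems.

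\begin{corollary}
Let $p\geq5$, and let $\alpha,\beta\in\pi_*\sphere$ be homogeneous. Suppose that for infinitely many $n$, and all $M\in\M$ of type $n$, every class in $\pi_*L_{\K(n)}M$ killed by $\alpha$ is killed by $\beta$. Then $\beta$ is a multiple of $\alpha$ in $\pi_*L_{\K(m)}\sphere$ for every $m\geq1$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the composite $\fib(\alpha)\to\sphere\xrightarrow{\beta}\Sigma^{-|\beta|}\sphere$ is $\K(m)$-locally null. So $\beta$ factors through $\alpha$ after $\K(m)$-localization.
\end{proof}

\end{document}
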